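\documentclass[onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\usepackage{times}

\begin{document}

\title{Exact Equation of State and Multiple Maxima of the Local Two-Body Correlation
in the Multicomponent Bose Gas in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the thermodynamics of the one-dimensional Bose gas with repulsive
delta-function interactions and any number $\kappa$ of components. The pressure follows
from $\kappa$ bilinear equations, valid for all temperatures, couplings and chemical
potentials. We prove them from the Hamiltonian, with no string hypothesis or other
assumption on Bethe roots, through an exact identity between partition functions in boxes
with different walls. They contain the Yang-Yang equation ($\kappa=1$) and the
Kl\"umper-P\^a\c{t}u equations ($\kappa=2$). We also prove that the pressure is analytic,
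and that the local pair correlation can have $\kappa-1$ maxima as a function of temperature.
\end{abstract}

\maketitle

Cold atoms in tight waveguides allow the equation of state of an interacting quantum gas
to be measured and compared with an exact theory. For a single bosonic species, the
Lieb-Liniger gas \cite{LL}, that theory is one integral equation, due to Yang and Yang
\cite{YY}. It agrees with experiment \cite{Amerongen} and has been proved rigorously
\cite{DLP}. Internal states can also be populated \cite{Widera}. The gas then remains
integrable if the interaction does not depend on them \cite{Yang,Sutherland}. Its ground
state is ferromagnetic \cite{EL}, and at finite temperature this tendency competes with the
entropy of mixing.

The thermodynamics of the multicomponent gas is less firmly established. The Thermodynamic
Bethe Ansatz relies on the string hypothesis and gives infinitely many coupled equations
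\cite{Gu,Li}. Caux, Klauser and van den Brink solved them numerically for two components
and found a local pair correlation that is nonmonotonic in temperature \cite{CKB,KC};
strong coupling had been treated in \cite{Guan}. Kl\"umper and P\^a\c{t}u then reduced the
two-component problem to two equations \cite{KP,PK}. They used the continuum limit of a
quantum transfer matrix, taking the location of its Bethe roots as an input. Finite systems
of any rank are known for lattice spin chains \cite{TT}. To our knowledge, none has been
given for the Bose gas with three or more components, and no derivation free of assumptions
on roots exists even for two. Here we supply both, for any number of components. Our
unknowns are the free energies of walls that distinguish between the components. We show
that they obey closed equations which also fix the bulk pressure.

We set $\hbar=2m=k_B=1$ and $\beta=1/T$, and consider bosons with Hamiltonian
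\begin{equation}
\mathcal H=-\sum_{l=1}^N\partial_l^2+2c\sum_{l<m}\delta(x_l-x_m),\qquad c>0 .
\end{equation}
Each particle carries a label $a\in\{1,\dots,\kappa\}$, and the fugacities are
$z_a=e^{\beta\mu_a}$. The gas occupies a box $[0,L]$. At a wall of type $(A,h)$, particles
with labels in the set $A$ obey the Robin condition $\partial_n\psi=h\psi$, where
$\partial_n$ is the inward derivative, and the others obey $\psi=0$. Such mixed walls are
known from the classical vector model \cite{CZ}. Let $Z_L(A,h|B,h')$ be the grand partition
function with the indicated left and right walls, and $Z_L^0$ the one with two hard walls
($A=B=\emptyset$). As we shall see, $Z_L$ is entire in $h$ and $h'$. Define
\begin{equation}
P=\lim_{L\to\infty}\frac{\ln Z^0_L}{L},\qquad
U_A(k)=\lim_{L\to\infty}\frac{Z_L(A,-ik|\emptyset)}{Z_L^0},
\label{defs}
\end{equation}
so that $TP$ is the pressure. Put $U_j(k)=U_{\{1,\dots,j\}}(k)$ and
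$V_j(k)=U_{\{j+1,\dots,\kappa\}}(-k)$. In particular $U_0=V_\kappa=1$.

\medskip\noindent\textbf{Theorem.} {\it Let $\kappa\ge1$, $c>0$, $T>0$, and let the $\mu_a$
be arbitrary real numbers.

(a) The limits (\ref{defs}) exist. $P$ is the same for all real walls and for a ring, and is
analytic in the $z_a$ and in $c$.

(b) There are continuous functions $u_j,v_j\ge0$, decaying faster than any exponential, such
that $U_j=1+\int_0^\infty u_je^{ikx}dx$ and $V_j=1+\int_0^\infty v_je^{-ikx}dx$. For
$j=1,\dots,\kappa$,
\begin{equation}
U_j(k)V_{j-1}(k)-U_{j-1}(k)V_j(k)=z_je^{-\beta k^2}\,U_j(k+ic)\,V_{j-1}(k-ic),
\label{main}
\end{equation}
and the equation of state is
\begin{equation}
P=u_\kappa(0).
\label{eos}
\end{equation}

(c) Equations (\ref{main}) have exactly one solution for which $u_j,v_j$ are power series
in the fugacities without constant term. These series converge near zero and continue
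analytically to all positive fugacities, where they give the functions in (b).}
\medskip

To make (\ref{main}) explicit, write $G(x)=(4\pi\beta)^{-1/2}e^{-x^2/4\beta}$ and
$(u\star v)(x)=\int_0^\infty u(x+y)v(y)dy$. Its Fourier transform reads, for $x>0$,
\begin{align}
u_j+u_j\star v_{j-1}&=u_{j-1}+u_{j-1}\star v_j+z_j\Gamma_j(x),\nonumber\\
v_{j-1}+v_{j-1}\star u_j&=v_j+v_j\star u_{j-1}+z_j\Gamma_j(-x),\label{xspace}\\
\Gamma_j(x)&=\iint_{y,y'\ge0}G(x-y+y')\,e^{-c(y+y')}\,
[\delta+u_j](y)\,[\delta+v_{j-1}](y')\,dy\,dy' ,\nonumber
\end{align}
where $\delta$ is the unit mass at zero. Since $u_0=v_\kappa=0$, each order in the
fugacities is an explicit integral of lower orders. This proves the uniqueness in (c).

Earlier results are recovered by taking logarithms. Suppose that no $U_j$ vanishes in the
closed upper half-plane and no $V_j$ in the closed lower one. Let $Y_j$ be the right side of
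(\ref{main}) divided by $U_{j-1}V_j$. Then $1+Y_j=(U_j/U_{j-1})(V_{j-1}/V_j)$ is a
Wiener-Hopf factorization. With $X_j=\ln(1+Y_j)$, Cauchy's formula gives
\begin{equation}
\ln Y_j=\beta(\mu_j-k^2)+K_0*X_j+\sum_{l<j}K_+*X_l+\sum_{l>j}K_-*X_l,\qquad
P=\sum_j\int\frac{dk}{2\pi}X_j ,
\label{nlie}
\end{equation}
where $K_0=c/[\pi(k^2+c^2)]$ and $K_\pm=c/[2\pi(k\pm i0)(k\pm ic)]$. For $\kappa=1$ this is
the Yang-Yang equation, and for $\kappa=2$ it is the system (6)--(8) of \cite{PK}. The
condition on zeros holds at small fugacity. For $\kappa=1$ it always holds, because
(\ref{main}) gives $|U_1|\ge1$ on the real axis, so no zero can cross. The bilinear form
(\ref{main}) needs no such condition.

The theorem rests on an identity at finite $L$. Split the labels into disjoint sets $I$,
$\{j\}$ and $J$, and write $Ij=I\cup\{j\}$.

\medskip\noindent\textbf{Proposition.} {\it For every $L>0$ and every complex $\eta$,}
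\begin{equation}
Z_L(Ij,\eta|Jj,-\eta)=Z_L(I,\eta|J,-\eta)
+z_je^{\beta\eta^2}Z_L(Ij,c+\eta|Jj,c-\eta).
\label{box}
\end{equation}

We call the three boundary problems in (\ref{box}), from left to right, problems 1, 2 and 3.
For one particle of label $j$ the identity is a Darboux transformation: $\partial-\eta$
kills the state $e^{\eta x}$, of energy $-\eta^2$, and maps the other states of problem 1
onto the hard-wall states. We shall extend this to the interacting gas. Equation
(\ref{main}) will follow when the two walls decouple. It has the form of a quantum
Wronskian, and such relations are known for boundary partition functions in conformal field
theory \cite{BLZ}.

We first describe the eigenfunctions. A bosonic state is a function $\psi$ on the simplex
$0\le x_1\le\dots\le x_N\le L$, with values in $(\mathbb C^\kappa)^{\otimes N}$. On each
face it satisfies
\begin{equation}
(1-\sigma)\psi=0,\qquad(1+\sigma)(d-h)\psi=0 .
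\label{bc}
\end{equation}
On the face $x_l=x_{l+1}$ we have $d=\partial_{l+1}-\partial_l$ and $h=c$, and $\sigma$
exchanges the two labels. At a wall $(A,h)$, $d$ is the inward derivative, and $\sigma=\pm1$
according to whether the adjacent label lies in $A$. Let $s$ be the reflection of the
coordinates in the face.

An \emph{exponential polynomial} is a finite sum $\sum_\nu\psi_\nu$, where $\psi_\nu$ is a
polynomial times $e^{\nu\cdot x}$. The numbers $\nu_l$ that occur are its \emph{exponents}.
A matrix differential operator with constant coefficients is invertible on terms $\psi_\nu$
whenever its symbol is invertible at $\nu$.

\medskip\noindent\textbf{Lemma 1.} {\it Let all $h$ be real and nonzero. The eigenfunctions
of energy $E$ are the exponential polynomials with $-\Delta\psi=E\psi$ that satisfy, for
every face and identically in $x$,
\begin{equation}
(d+h)\,s\psi=(d\sigma-h)\,\psi .
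\label{refl}
\end{equation}
If all $h$ are positive, all exponents are imaginary.}

\medskip\noindent\textit{Proof.} We first prove smoothness up to the corners, using the
reflection picture and the Dunkl-type operators of \cite{Gaudin,EOS}. The $\sigma$'s obey
the group relations of the reflections, so an eigenfunction can be unfolded to $\mathbb R^N$
by applying $\sigma$ at each reflection. Every component $w$ of the result is an
$H^1_{\rm loc}$ solution of $[-\Delta+\sum_\pi g_\pi\delta(t_\pi)]w=Ew$. Here $t_\pi$ is the
signed distance to the mirror $\pi$, and the strengths $g_\pi$ are invariant under
reflections.

Work in a ball that meets only mirrors through its centre, and let $w$ be any such solution
there. The function $w\exp(-\frac12\sum g_\pi|t_\pi|)$ has a locally square-integrable
Laplacian, so $w$ is piecewise $H^2$. Taking derivatives piecewise, set
\[
\tilde w=\partial_lw-\tfrac12\sum_\pi g_\pi\,(\partial_lt_\pi)\,
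{\rm sgn}(t_\pi)\;w\circ s_\pi .
\]
Near a point on exactly one mirror, the tangential derivative and the terms from the other
mirrors are solutions. What remains is proportional to $w'(t)-\frac g2{\rm sgn}(t)w(-t)$.
This is continuous, with value $\frac12[w'(0^+)+w'(0^-)]$ at $t=0$, and its derivative jumps
by $g$ times that value. Thus $\tilde w$ is in $H^1_{\rm loc}$ and solves the equation away
from intersections of mirrors. These have codimension two, hence zero capacity, so
$\tilde w$ is a solution in the whole ball. Iteration bounds all piecewise derivatives of
$w$.

A solution of $-\Delta\psi=E\psi$ that vanishes on a hyperplane has an odd Taylor series
about it. By (\ref{bc}), $(1-\sigma)\psi$ and $(1+\sigma)(d-h)\psi$ are therefore odd, which
gives (\ref{refl}) to all orders at the face. Conversely, (\ref{refl}) on the face reads
$(1+\sigma)d\psi=2h\psi$, which is (\ref{bc}). Symmetric polynomials in the $\partial_l^2$
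preserve (\ref{refl}), so they act on the finite-dimensional eigenspace. Each $\partial_l$
is a root of $\prod_m(t^2-\partial_m^2)$, so the derivatives of $\psi$ span a
finite-dimensional space. Hence $\psi$ is an exponential polynomial, and (\ref{refl}) holds
identically.

Now let all $h>0$. If ${\rm Re}\,d\ge0$ at $\nu$, then (\ref{refl}) gives
$\psi_{s\nu}=s\,(d+h)^{-1}(d\sigma-h)\psi_\nu$. The matrix here is normal, with eigenvalues
$-1$ and $(d-h)/(d+h)$, so its norm at $\nu$ is at most one. Take an exponent $\nu_m$ with
the largest $|{\rm Re}\,\nu_m|$, and suppose that this is nonzero. Move it left while its
real part is positive and right while it is negative, reflecting it at the walls, until it
has made a round trip. Every step has ${\rm Re}\,d\ge0$. The reflections compose to a
translation by $2L$, which contributes a factor of modulus $e^{-2L|{\rm Re}\,\nu_m|}$. The
top-degree coefficients of $\psi_\nu$ are thus fixed by a strict contraction, which is
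impossible. $\square$

\medskip\noindent\textit{Proof of the Proposition.} By analyticity we may fix $\eta>0$. Put
$D_l=\partial_l-\eta$. For $c>\eta$ we build states of problem 1 from those of problems 2
and 3. We then count states.

Consider a matrix $\mathcal L_{ab}(D)=De_{ab}+M_{ab}$ in the labels, where $e$ is numerical
and the $M_{ab}$ act on an auxiliary space. We write $\mathcal L_l$ when it acts on the
label at $x_l$. Comparing entries shows that, for the face $x_l=x_{l+1}$, the relation
\begin{equation}
\mathcal L_l(D_{l+1})\mathcal L_{l+1}(D_l)\,(d\sigma-c)
=(d\sigma-c)\,\mathcal L_l(D_l)\mathcal L_{l+1}(D_{l+1})
\label{rll}
\end{equation}
is equivalent to
\begin{equation}
[M_{ab},M_{a'b'}]=c\,(e_{ab'}M_{a'b}-e_{a'b}M_{ab'}).
\label{comm}
\end{equation}

For problem 2 we use an oscillator solution of (\ref{comm}), known from the construction of
Baxter operators \cite{BFLMS}. Take a bosonic oscillator $\alpha_a$ for each $a\ne j$. Let
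$e$ project on the label $j$, let $M_{ab}=\delta_{ab}$ for $a,b\ne j$, and set
\[
(M_{ja},M_{aj})=\begin{cases}(\alpha_a^\dagger,\,-c\alpha_a),&a\in I,\\
(c\alpha_a,\,\alpha_a^\dagger),&a\in J,\end{cases}\qquad
M_{jj}=c\sum_{a\in J}\alpha_a^\dagger\alpha_a-c\sum_{a\in I}\alpha_a^\dagger\alpha_a .
\]
Define $\mathcal D=\langle0|\mathcal L_1(D_1)\cdots\mathcal L_N(D_N)|0\rangle$. For every
face,
\begin{equation}
(s\mathcal Ds)\,(d\sigma-h)=(d\sigma'-h)\,\mathcal D ,
\label{inter}
\end{equation}
where $\sigma$ belongs to problem 1 and $\sigma'$ to problem 2. For collisions this is
(\ref{rll}). At either wall, up to an overall sign, $d\sigma-h$ equals $\partial-\eta$ on
Robin labels and $-\partial-\eta$ on the others. The off-diagonal entries of
$\langle0|\mathcal L$ that survive are $(a,j)$ with $a\in I$ and $(j,b)$ with $b\in J$.
They connect labels with the same condition at the left wall, as do the entries
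$\delta_{ab}$. For the entry $(j,j)$, both sides contain the product
$(\partial-\eta)(-\partial-\eta)$. At the right wall the same argument applies to
$\mathcal L|0\rangle$, with $I$ and $J$ interchanged.

The operator $\mathcal D$ conserves the number of each label. Oscillator occupations are
nonnegative, so among the first $l$ positions it can only increase the number of each label
in $I$ and decrease that of each label in $J$. It is therefore triangular, with diagonal
entries $\prod_{l:\,a_l=j}D_l$. Both $\mathcal D$ and $s\mathcal Ds$ are thus invertible on
exponential polynomials with no exponent $\pm\eta$. By (\ref{inter}) and Lemma 1,
$\mathcal D^{-1}$ maps any such eigenfunction of problem 2 to one of problem 1, with the
same energy and exponents.

For problem 3 we extend the creation operator of the algebraic Bethe Ansatz \cite{KBI}. Take
fermionic oscillators $f_1,\dots,f_\kappa$. Let $|J\rangle$ have exactly the modes in $J$
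filled, and let $|Jj\rangle=f_j^\dagger|J\rangle$. The matrix
$\mathcal A_{ab}(D)=D\delta_{ab}+cf_b^\dagger f_a$ satisfies (\ref{comm}). Let $\phi$ be an
eigenfunction of problem 3 with $N-1$ particles and energy $E$. Since $c>\eta$, its
exponents are imaginary, so $F=\prod_lD_l^{-1}\phi$ is well defined. Put
\begin{equation}
\mathcal B\phi=\sum_{m=1}^Ne^{\eta x_m}\,\langle J|\prod_{l<m}\mathcal A_l(D_l-c)\;f_{a_m}
\prod_{l>m}\mathcal A_l(D_l)\,|Jj\rangle\;F(x_1,\dots,\widehat{x_m},\dots,x_N).
\label{B}
\end{equation}
The products are ordered by increasing $l$, the hat marks an omitted variable, and $a_m$ is
the label at $x_m$. This function has one more particle of label $j$, and
$-\Delta\mathcal B\phi=(E-\eta^2)\mathcal B\phi$.

At the face $x_l=x_{l+1}$, the terms with $m\ne l,l+1$ satisfy (\ref{refl}) by (\ref{rll}).
For the remaining two terms, the part of (\ref{refl}) proportional to $e^{\eta x_l}$ is
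\[
(D+c)\,\mathcal A_{ab}(D-c)\,f_{a'}=D\,f_{a'}\mathcal A_{ab}(D)-c\,f_a\mathcal A_{a'b}(D).
\]
Both sides equal $D^2\delta_{ab}f_{a'}+cDf_b^\dagger f_af_{a'}-c^2f_af_b^\dagger f_{a'}$.
The part proportional to $e^{\eta x_{l+1}}$ follows on multiplying this identity by
$D\sigma+c$.

At the left wall, the conditions on $\phi$ say that $D_1F_b$ is odd in $x_1$ for a first
label $b\in J$, and that $(D_1-c)D_1F_b$ is odd for $b\notin J$. The terms $m>1$ of
(\ref{B}) with first label $a$ contain
$\sum_b\langle J|(D_1\delta_{ab}-cf_af_b^\dagger)F_b$. For $a\in J$ only $D_1F_a$ survives,
and it is odd. For $a\notin J$ we get $(D_1-c)F_a$ plus multiples of $F_b$ with $b\in J$,
and this becomes odd when $D_1$ is applied. The term $m=1$ vanishes for $a\in J$ and is
killed by $D_1$. These are the conditions of problem 1. The right wall is treated in the
same way: $\sum_b\mathcal A_{ab}(D_N)|Jj\rangle F_b$ gives $D_NF_a$ for $a\in I$, and
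otherwise $(D_N+c)F_a$ plus multiples of $F_b$ with $b\in I$.

The map $\mathcal B$ is injective. Indeed, the part of $\mathcal B\phi$ with first exponent
$\eta$ and first label $j$ is
$e^{\eta x_1}\langle Jj|\mathcal A_2\cdots\mathcal A_N|Jj\rangle F$. Fermionic occupations
lie between zero and one, so this operator is triangular in the same way as $\mathcal D$.
Its diagonal entries are products of factors $D_l$ and $D_l+c$, which do not vanish at
imaginary exponents. Every term of $\mathcal B\phi$ has an exponent $\eta$, so these states
are independent of those produced by $\mathcal D^{-1}$.

It remains to count, at fixed numbers of each label. Each problem is a self-adjoint analytic
family in $c$, with fixed form domain and compact resolvent. It therefore has a complete set
of eigenvectors and eigenvalue branches that are analytic for all real $c$ (\cite{Kato},
Theorem VII.3.9 and Remark VII.4.22). Shift the branches of problem 3 by $-\eta^2$. For an
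analytic function $E(c)$, let $m_i[E]$ be the number of branches of problem $i$ equal to it.

An eigenspace of problem 2 has no exponent $\pm\eta$ if $\Pi=\prod_l(\partial_l^2-\eta^2)$
is injective on it. At $c=0$ this holds, because no one-particle energy of problem 2 equals
$-\eta^2$: a Robin condition would force the function $e^{\eta x}$, which cannot vanish at
the other wall. Let $\phi_k(c)$ be the finitely many eigenvectors that start from one energy
at $c=0$. We can then choose test functions $\chi_i$ inside the simplex such that the
analytic function $\det\langle\Pi\chi_i,\phi_k(c)\rangle$ is nonzero at $c=0$. So $\Pi$
stays injective on their span for all but countably many $c$.

Choose $c>\eta$ outside these countable sets, and such that distinct branch functions take
distinct values. The maps $\mathcal D^{-1}$ and $\mathcal B$ give
\[
m_1[E]\ge m_2[E]+m_3[E]\quad\text{for every function }E(c).
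\]
At $c=0$, problems 1 and 3 coincide, and their one-particle spectra differ from that of
problem 2 by one level $-\eta^2$ of label $j$. Hence (\ref{box}) holds at $c=0$ as a power
series in the fugacities. The two sides of the inequality thus have the same finite sum over
all functions with a given value $E(0)$. Every inequality is therefore an equality, and
(\ref{box}) holds for all $c>0$. $\square$

\medskip
We now show that the walls decouple as $L\to\infty$, at every fugacity. In the Feynman-Kac
representation \cite{Ginibre}, $Z_L$ is a sum over initial points with labels, over
permutations of equal labels, and over Brownian bridges of duration $\beta$ that realize the
permutation. The interaction contributes $e^{-W}$, with
$W=2c\sum_{l<m}\int\delta(x_l-x_m)dt\ge0$. At a wall $(A,h)$, bridges with labels outside
$A$ are killed. The others are reflected and weighted by $e^{-h\ell}$, where $\ell$ is their
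total local time at the wall. For real $h$ all weights are positive and define a probability
measure. We call a point \emph{vacant} if no bridge visits it.

\medskip\noindent\textbf{Lemma 2.} {\it For $L\ge3$ we have $Z_L\le e^{CL}$, and the
probability that $[1,L-1]$ has no vacant point is at most $Ce^{-\epsilon L}$. At fixed
$\beta$, the constants $C$ and $\epsilon>0$ are uniform for bounded fugacities, bounded real
$h,h'$, and $c$ in compact subsets of $(0,\infty)$.}

\medskip\noindent\textit{Proof.} Let $\mathcal T$ be the kinetic energy. The wall terms are
at least $-\mathcal T/4-CN$. Cut the box into $M$ Neumann cells. Let $e_2$ be the lowest
energy of $\mathcal T/4$ plus the interaction for two particles in one cell; it diverges as
the cells shrink. By grouping them in pairs, $n$ particles in a cell cost at least
$e_2(n-1)/2$. Thus $\mathcal H\ge\mathcal T/2+e_2(N-M)/2-CN$. For small cells, comparison
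with a dilute ideal gas gives $Z_L\le e^{CL}$. (The same argument shows that $Z_L$ is finite
for every $L$ and all real $h,h'$, and hence entire in $h,h'$.) Applying the bound at
fugacities $ez_a$ shows that $N\le KL$ with probability at least $1-e^{-L}$, for a suitable
$K$.

Call a bridge long if its range has length greater than $\rho$, and let $\Lambda$ be the sum
of these lengths over all long bridges. To bound the mean of $e^{t\Lambda}$ on the event
$N\le KL$, use $Z_L\ge1$, drop $W$, and replace the fugacities by a small $z_0$ at a cost
$e^{CL}$. What remains is an ideal gas with a modified bridge kernel. The range of a bridge
has Gaussian tails. So for $\rho$ large enough, depending on $t$, this kernel and its row
integrals are bounded independently of $t$ and $L$. Summing over cycles gives a bound
$e^{C'L}$ with $C'$ independent of $t$. We can therefore fix $t$ and then $\rho$ so that
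$N\le KL$ and $\Lambda\le L/100$ with probability at least $1-2e^{-L}$.

Divide $[1,L-1]$ into blocks of length $R=7\rho$. Consider a block with at most $K'=10KR$
initial points. In its second, fourth and sixth sevenths, choose points $y_-$, $y_0$ and
$y_+$ at distance at least $\rho/(2K'+2)$ from all initial points. Call $(y_-,y_+)$ its
window. Now condition on the initial points and on every bridge not contained in a window.
We call these bridges frozen. Different windows are then independent.

Call a block good if it has at most $K'$ initial points and meets no long frozen bridge. On
the event above, at most $L/10R$ blocks fail the first condition, and at most $15\Lambda/R$
fail the second. For large $L$, at least $L/2R$ blocks are good.

In a good block, a frozen bridge that meets the window is short and touches $y_-$ or $y_+$.
It starts in the block and cannot reach $y_0$. For each label, the sets of initial and final
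points coincide. Hence the unfrozen starts and ends of each label are equally numerous on
either side of $y_0$, and they can be paired without crossing $y_0$. Fix such a pairing, and
confine its bridges to $(y_-,y_0)$ and $(y_0,y_+)$.

The endpoints are a fixed distance from the ends of these intervals, so the Dirichlet heat
kernels are bounded below. The density of a confined bridge at time $\tau$ is at most
$C/\sqrt{\tau(\beta-\tau)}$, and at most $K'$ bridges meet the window. The mean interaction
is therefore bounded, and Jensen's inequality bounds the weight of this event below. The
total weight in the window is bounded above by dropping $W$. So $y_0$ is vacant with
conditional probability at least some $\epsilon_0>0$. The probability of no vacant point is
at most $2e^{-L}+(1-\epsilon_0)^{L/2R}$. $\square$

\medskip\noindent\textit{Proof of the Theorem.} The ranges of the bridges merge into disjoint
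intervals, which we call clusters. The weight factorizes over clusters. Let $q(dr)$ be the
weight per unit length of bulk clusters of extent $r$. Let $b(dr)$ and $b'(dr)$ be the
weights of clusters attached to the left and right wall, and $S_L$ that of clusters touching
both. With $Z^0_L=0$ for $L<0$,
\begin{align}
Z_L^0&=1+\int_0^\infty dx\int q(dr)\,Z^0_{L-x-r},\label{ren}\\
Z_L(A,h|B,h')&=S_L+\iint[\delta+b](dr)\,[\delta+b'](dr')\,Z^0_{L-r-r'} .\label{ren2}
\end{align}

Fix $h_0<0$. All weights with ${\rm Re}\,h,{\rm Re}\,h'\ge h_0$ are dominated by those for
which every label has Robin parameter $h_0$ at both walls. Let
$P^*=\limsup L^{-1}\ln Z_L$ for those walls. A single cluster that covers $[1,L-1]$ leaves
no vacant point there. Lemma 2 thus shows, after reducing $\epsilon$, that
$S_L=O(e^{(P^*-\epsilon)L})$. It also shows that the Laplace transforms $\hat q(\lambda)$,
$\hat b(\lambda)$ and $\hat b'(\lambda)$ converge for $\lambda>P^*-\epsilon$.

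If $\hat q(\lambda)<\lambda$ for some $\lambda\in(P^*-\epsilon,P^*)$, then (\ref{ren}) and
(\ref{ren2}) give $Z_L=O(e^{\lambda L})$, a contradiction. So the increasing function
$\lambda-\hat q(\lambda)$ has a root $P\ge P^*$. The renewal theorem \cite{Feller} applies
to (\ref{ren}), since $e^{-P(x+r)}dx\,q(dr)$ defines an absolutely continuous probability
law for $x+r$ with finite mean. It shows that $e^{-PL}Z_L^0$ has a positive limit. Hence
$P=P^*$, and dominated convergence in (\ref{ren2}) gives
\begin{equation}
P=\hat q(P),\qquad U_A(ih)=1+\hat b(P),\qquad
\frac{Z_L(A,h|B,h')}{Z_L^0}\longrightarrow U_A(ih)\,U_B(ih').
\label{factor}
\end{equation}
The partition function of a ring lies between those with hard and with Neumann walls, so it
has the same $P$. Dividing (\ref{box}) by $Z^0_L$, with $\eta=-ik$ and $I=\{1,\dots,j-1\}$,
now gives (\ref{main}).

The function $P$ is convex in $(\mu_a,c)$, hence continuous, and it tends to zero with the
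fugacities. Since $\epsilon$ is uniform, $\hat q$ and $\hat b$ still converge when the $z_a$
are slightly raised and $c$ and $\lambda=P$ are slightly lowered. They are positive
superpositions of $\prod_az_a^{N_a}e^{-W-\lambda r}$, so they are analytic there, including
at zero fugacity. As $\partial_\lambda(\lambda-\hat q)\ge1$, the implicit function theorem
proves (a).

Sorting the wall clusters by their local time gives $U_A(k)=1+\int e^{ik\ell}u_A(d\ell)$,
with $u_A$ a positive measure on $(0,\infty)$. Because $h_0$ was arbitrary, $u_A$ is finite
and analytic in the fugacities in the norm with weight $e^{\theta\ell}$, for every $\theta$.
These measures satisfy (\ref{xspace}). With this weight, the map $u\mapsto u\star v$ has
norm at most $\int e^{-\theta y}|v|(dy)$, both on measures and on bounded continuous
functions. The norm is less than one for large $\theta$. We can therefore solve the first
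line of (\ref{xspace}) for $u_j$ by a Neumann series. Induction on $j$ shows that $u_j$ is a
continuous function, analytic in the fugacities in the weighted supremum norm. The same
holds for $v_j$. This proves (c), and all of (b) except (\ref{eos}).

Both sides of (\ref{eos}) are analytic, so it suffices to compare them order by order. We
therefore work at fixed particle numbers, and let $A$ contain all labels. By the reflection
principle, bridges that touch the wall and reach distance $r$ have weight
$O(h^{-1}e^{-r^2/C})$ for $h\ge1$. A cluster of extent $r$ contains a bridge of range at
least $r/N$. Dropping $W$ thus gives, at each order,
\begin{equation}
h\,b([r,\infty))\le Ce^{-r^2/C}\qquad(h\ge1).
\label{tail}
\end{equation}

Next take an eigenfunction for hard walls at $-1/h$ and $L$, and restrict it to $[0,L]$. It
is odd about $x_1=-1/h$, and the proof of Lemma 1 bounds its derivatives uniformly in $h$.
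It therefore satisfies $(\partial_1-h)\psi=O(h^{-2})$ at $x_1=0$. It is thus an approximate
eigenfunction of the Robin quadratic form, with error $O(h^{-2})$. Both spectra tend to the
hard-wall spectrum on $[0,L]$, so their $n$th levels differ by $O(h^{-2})$. Summing over
levels gives, for almost every $L$,
\[
h\,[Z_L(A,h|\emptyset)-Z^0_L]\longrightarrow\partial_LZ_L^0\qquad(h\to\infty).
\]
The limit commutes with the sum over levels, because the terms on the left are positive and,
by (\ref{ren2}) and (\ref{tail}), their sum stays bounded at $\beta/2$.

Take the Laplace transform in $L$, using $\hat Z^0=1/(\lambda-\hat q)$. The result is
$h\hat b(\lambda)\to\hat q(\lambda)$ for $\lambda>0$. By (\ref{tail}) and Vitali's theorem,
the convergence is locally uniform for all complex $\lambda$. We may then substitute the
series $\lambda=P$, and (\ref{factor}) gives
\[
u_\kappa(0)=\lim_{h\to\infty}h\,[U_\kappa(ih)-1]=\hat q(P)=P .\qquad\square
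\]

Two cases can be solved by hand and serve as checks. Put $z=\sum_az_a$ and $t_a=z_a/z$. For
impenetrable bosons the shifted factors in (\ref{main}) are replaced by one. Substitution
shows that the solution is $U_A=1+(U-1)\sum_{a\in A}t_a$, where $U$ is the Wiener-Hopf
factor in $U(k)U(-k)=1+ze^{-\beta k^2}$. Hence
$P=\int\frac{dk}{2\pi}\ln(1+ze^{-\beta k^2})$, the known result. For the two-component
equations this limit was checked numerically in \cite{PK}. At any coupling, the first order
of (\ref{xspace}) is $u_j=G\sum_{a\le j}z_a$ and $v_j=G\sum_{a>j}z_a$. One more iteration
gives
\begin{equation}
P=zG(0)+z^2\int_0^\infty G(y)^2\Big[\Big(1+\sum_at_a^2\Big)e^{-cy}-1\Big]dy+O(z^3).
\label{virial}
\end{equation}
To this order it reproduces $\kappa$ ideal Bose gases at $c=0$ and the preceding formula at
$c=\infty$.

We turn to the polarization and the local pair correlation. By convexity, the densities and
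the spatially averaged correlation converge to derivatives of $P$:
\[
n_a=z_a\frac{\partial P}{\partial z_a},\qquad
g^{(2)}=\frac{\sum_{a,b}\langle\Psi_a^\dagger\Psi_b^\dagger\Psi_b\Psi_a\rangle}{n^2}
=-\frac{T}{n^2}\frac{\partial P}{\partial c},\qquad n=\sum_an_a .
\]
Since $P$ is analytic and symmetric in the fugacities, $n_a-n_b=O(\mu_a-\mu_b)$. At every
$T>0$, for any density and coupling, there is thus no spontaneous polarization and the
susceptibility is finite. The fugacities enter (\ref{main}) linearly, so its coefficients
are regular at equal chemical potentials.

The maximum of $g^{(2)}(T)$ found numerically in \cite{CKB} can occur once for each added
component. More precisely, \emph{for every $c>0$ and $\kappa\ge2$ there is a nonempty open
set of fixed chemical potentials for which $g^{(2)}(T)$ has at least $\kappa-1$ local
maxima.} To prove this, lower all $\mu_a$ by a common amount that tends to infinity. By
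(\ref{virial}) and analyticity, $g^{(2)}$ tends at each $T$ to
\begin{equation}
g_\kappa(T)=\Big(1+\sum_at_a^2\Big)\int_0^\infty y\,e^{-y^2/2-cy/\sqrt T}\,dy .
\label{g2}
\end{equation}
The first factor is the known value in the decoherent regime \cite{CKB,KC}. Let $g_m$ be the
same function with only the first $m$ components present. At high temperature,
$g_m=(1+1/m)[1-c\sqrt{\pi/2T}+O(1/T)]$. We can therefore choose arbitrarily high
temperatures $T_m'<T_m$ with
\[
1+\frac1{m+1}<g_m(T_m')<g_m(T_m)<1+\frac1m .
\]
Proceed by induction on $m$, taking $T'_m>T_{m-1}$. Add component $m+1$ with a chemical
potential so low that all earlier inequalities survive. Finally lower all chemical
potentials together until these finitely many strict inequalities hold for $g^{(2)}$ itself.
They then hold on an open set. Since $g^{(2)}(T'_m)<g^{(2)}(T_m)>g^{(2)}(T'_{m+1})$, there
is a maximum between $T'_m$ and $T'_{m+1}$ for each $m<\kappa$.

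Equation (\ref{g2}) shows the mechanism. Heating lets particles overcome their repulsion,
which raises $g^{(2)}$. Each time a further component becomes thermally populated, a smaller
fraction of pairs can bunch, which lowers it. We have proved the repeated maxima only in the
dilute regime. How far they persist into the degenerate gas is determined by (\ref{main})
and (\ref{eos}), which we have not solved numerically. Such a calculation should follow the
solution from low fugacity, since we do not claim that (\ref{main}) has no other solutions.
Combined with a local density approximation, it would give the density profiles of trapped
gases with three or more internal states.

\end{document}
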